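\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand \R {{\mathbb{R}}}
\newcommand \B {{\mathbb{B}}}
\newcommand \E {{\mathbb{E}}}
\newcommand \Sph {{S^{n-1}}}
\newcommand \Mat {{\R^{n\times k}}}
\newcommand \CC {{\mathcal{C}}}
\newcommand \Ell {{\mathcal{E}}}
\newcommand \I {{\operatorname{Id}}}
\newcommand \sym {{\operatorname{Sym}}}
\newcommand \symp {{\operatorname{Sym}_+}}
\DeclareMathOperator{\tr}{tr}

\title[The optimal $MM^*$ estimate]{Positions approaching John's position and the optimal $MM^*$ estimate for symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every origin-symmetric convex body $K\subseteq\R^n$ has a position in which $M(K)M^*(K)\le C\sqrt{\log(1+d_K)}\le C\sqrt{\log(1+n)}$, where $d_K$ is the Banach--Mazur distance from $K$ to the Euclidean ball.
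This replaces the logarithm in the estimate of Figiel, Tomczak-Jaegermann and Pisier by its square root, and it is sharp for the cube.
The position is obtained by projecting a Gaussian matrix onto the set of linear maps that send the $k$-dimensional ball into $K$, with $k$ of order $\log(1+d_K)$.
As $k\to\infty$, the same construction yields John's position and an isotropic measure on its contact points.
\end{abstract}
\maketitle

\section{Introduction}
Throughout this paper $K\subseteq\R^n$ is a convex body with $K=-K$, and $\B^n$ is the Euclidean unit ball.
The images of $K$ under invertible linear maps are its {\it positions}.
The best known of them is {\it John's position}, in which $\B^n$ has the largest volume among the ellipsoids contained in $K$.
It is characterized by the contact points of $K$ with the ball.

\begin{theorem}[John \cite{John}, Ball \cite{Ball}]
\label{thm_john}
Suppose that $\B^n\subseteq K$. Then $K$ is in John's position if and only if some non-negative measure $\mu$ on $\Sph\cap\partial K$ satisfies
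\begin{equation}
\label{eq_john}
\int uu^\top d\mu(u)=\I .
\end{equation}
\end{theorem}

Measures satisfying \eqref{eq_john} are called {\it isotropic}. Giannopoulos and Milman \cite{GM} showed that they describe many other extremal positions.
Artstein-Avidan and Katzin \cite{AK} obtained John's measure as a limit along a one-parameter family of positions. Ba\^eta and Haddad \cite{BH} introduced a related family in which each step is a convex minimization problem.
We study another family of positions that tends to John's position and is built from a convex minimization problem.
Its main interest is that an intermediate member of the family solves the $MM^*$ problem, which we now recall.

Let $\|\cdot\|_K$ be the norm with unit ball $K$, let $h_K$ be the support function of $K$, and let $\sigma$ be the uniform probability measure on $\Sph$. Put
\[
M(K)=\int_\Sph\|u\|_K\,d\sigma(u),\qquad M^*(K)=\int_\Sph h_K(u)\,d\sigma(u).
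\]
The product $M(K)M^*(K)$ is at least $1$, and the problem is to determine how small it can be made by a choice of position.
John's position is not suitable, since for $\B^{n/2}\times[-1,1]^{n/2}$ the product has order $\sqrt n$.
The classical bound is the following. Here $d_K\le\sqrt n$ is the Banach--Mazur distance from $K$ to $\B^n$, and $C,c$ denote positive absolute constants that may change from line to line.

\begin{theorem}[Lewis \cite{Lewis}, Figiel and Tomczak-Jaegermann \cite{FT}, Pisier \cite{Pisier81}]
\label{thm_classical}
There is a position $L$ of $K$ with $M(L)M^*(L)\le C\log(1+d_K)$.
\end{theorem}

This estimate is one of the basic tools of asymptotic convex geometry. It underlies the classical proofs of the quotient of subspace theorem and of the reverse Santal\'o and Brunn--Minkowski inequalities, see \cite{PisierBook, AGM}.
The largest known value of the minimal product for symmetric bodies has order $\sqrt{\log n}$ and comes from the cube. It has been a long-standing question whether this is the true order.
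Pisier \cite{Pisier81} showed that it is for unconditional bodies.
Theorem \ref{thm_classical} is proved by bounding the $K$-convexity constant, and Bourgain \cite{Bourgain} showed that this constant can have order $\log n$. So that route cannot give more in general.

There has been much recent progress without the symmetry assumption.
After the polylogarithmic bound of Bizeul and Klartag \cite{BK}, Bizeul \cite{Bizeul} proved that $MM^*\le C\log n$ for every convex body in isotropic position. This order is optimal for the simplex.
Paouris and Pathak \cite{PP} found the optimal bound for the minimal mean width in terms of the volume.
In these works $M$ and $M^*$ are compared separately with the volume radius, and each comparison costs a factor $\sqrt{\log n}$.
In isotropic position both factors can be lost at once, even for a symmetric body \cite{Bizeul}.

Our main result answers the question.

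\begin{theorem}
\label{thm_main}
Every origin-symmetric convex body $K\subseteq\R^n$ has a position $L$ with
\[
M(L)M^*(L)\le C\sqrt{\log(1+d_K)}\le C\sqrt{\log(1+n)}.
\]
For the cube, these bounds are optimal up to the value of $C$.
\end{theorem}

Arguments that use Theorem \ref{thm_classical} can now use Theorem \ref{thm_main} instead. We give two examples.
The first is Milman's quotient of subspace theorem \cite{Milman}, where the classical bound is $C\varepsilon^{-1}\log(1/\varepsilon)$ (see \cite[Chapter 8]{PisierBook}).
For this application it is essential that the first bound in Theorem \ref{thm_main} does not involve the dimension.

\begin{coro}
\label{cor_qs}
For $0<\varepsilon\le1/2$, every $n$-dimensional real normed space has a quotient of a subspace, of dimension at least $(1-\varepsilon)n$, whose Banach--Mazur distance to a Euclidean space is at most $C\varepsilon^{-1}\sqrt{\log(1/\varepsilon)}$.
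\end{coro}

The second is the flatness theorem for symmetric bodies, for which Banaszczyk \cite{Ban} obtained the bound $Cn\log(1+n)$.

\begin{coro}
\label{cor_flat}
If a translate of $K$ is disjoint from $\mathbb Z^n$, then $h_K(y)\le Cn\sqrt{\log(1+n)}$ for some $y\in\mathbb Z^n\setminus\{0\}$.
\end{coro}

We now describe the positions.
Fix an integer $k\ge2$ and equip the space $\Mat$ of $n\times k$ matrices with the Frobenius inner product. The set
\[
\Ell_k(K)=\{T\in\Mat: T\B^k\subseteq K\}
\]
is a convex body that parametrizes the centered ellipsoids of dimension at most $k$ contained in $K$. It satisfies $\Ell_k(AK)=A\,\Ell_k(K)$.
We call a convex body $\CC\subseteq\Mat$ {\it invariant} if $\CC U=\CC$ for every $U\in O(k)$. Clearly $\Ell_k(K)$ is invariant.
Let $\Pi_\CC(X)$ be the point of $\CC$ nearest to $X$.
Let $G\in\Mat$ have independent standard Gaussian entries, and put
\[
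\Gamma=\frac2{\sqrt k}\,G,\qquad\text{so that}\qquad\E\,\Gamma\Gamma^\top=4\,\I .
\]
We ask that $\Pi_\CC(\Gamma)$ and $\Gamma-\Pi_\CC(\Gamma)$ be equally correlated with $\Gamma$.

\begin{definition}
An invariant convex body $\CC\subseteq\Mat$ is \emph{balanced} if
\[
\E\,\Pi_\CC(\Gamma)\Gamma^\top=2\,\I .
\]
The body $K$ is in \emph{$k$-balanced position} if $\Ell_k(K)$ is balanced.
\end{definition}

Write $\sym$ for the symmetric $n\times n$ matrices and $\symp$ for the positive definite ones.

\begin{theorem}
\label{thm_balanced}
For every $k\ge2$ there is $A\in\symp$ such that $AK$ is in $k$-balanced position.
If $K$ is in $k$-balanced position, then $\B^n\subseteq K\subseteq2n\B^n$ and
\[
M(K)\le C\sqrt{\frac{k+\log d_K}{n}},\qquad M^*(K)\le C\sqrt{\frac{n(k+\log d_K)}{k}}.
\]
\end{theorem}

Thus for $k$ of order $\log n$ the body contains $\B^n$, and both $M(K)$ and $M^*(K)$ are at most a constant times their values for the cube $[-1,1]^n$.

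The relation with Theorem \ref{thm_john} comes from the Lagrange multipliers of the nearest point problem.
If $T=\Pi_{\Ell_k(K)}(X)$, then by Lemma \ref{lem_contact} there is a finite, even, non-negative measure $\mu$ on $\Sph$ with
\begin{equation}
\label{eq_contact}
X-T=\Big(\int uu^\top d\mu(u)\Big)T,\qquad |T^\top u|=h_K(u)\ \text{ on the support of }\mu .
\end{equation}
So $\mu$ is carried by the normals at the points where the ellipsoid $T\B^k$ touches $\partial K$. We call it a {\it contact measure} of $(K,X)$.

\begin{theorem}
\label{thm_limit}
Let $K$ be in John's position. For each $k\ge 2$ choose $A_k\in\symp$ such that $A_kK$ is in $k$-balanced position. Then $A_k\to\I$ as $k\to\infty$.

Moreover, let $g_1,g_2,\ldots$ be independent standard Gaussian vectors in $\R^n$, let $\Gamma_k=2k^{-1/2}(g_1,\ldots,g_k)$, and let $\mu_k$ be a contact measure of $(A_kK,\Gamma_k)$.
Almost surely, the $\mu_k$ have bounded mass, and every weak limit point of this sequence is supported in $\Sph\cap\partial K$ and satisfies \eqref{eq_john}.
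\end{theorem}

The estimates in Theorem \ref{thm_balanced} come from the following comparison principle. We apply it once to the nearest point map and once to the residual.
A map $F:\Mat\to\Mat$ is {\it equivariant} if $F(XU)=F(X)U$ for every $X$ and every $U\in O(k)$.

\begin{theorem}
\label{thm_comparison}
Let $k\ge2$ and let $F:\Mat\to\Mat$ be the gradient of a $C^1$ function. Assume that $F$ is $1$-Lipschitz and equivariant, and that $\E\,F(G)G^\top=\frac k2\,\I$.
Then, for every origin-symmetric convex body $\CC\subseteq\Mat$,
\[
\E\|G\|_\CC\le C\sqrt{1+\frac{\log d_\CC}k}\ \E\|F(G)\|_\CC .
\]
\end{theorem}

\begin{coro}
\label{cor_invariant}
For every invariant convex body $\CC\subseteq\Mat$, $k\geq 2$, there is $A\in\symp$ with
\[
M(A\CC)M^*(A\CC)\le C\Big(1+\frac{\log d_\CC}k\Big).
\]
In particular, the product is bounded by an absolute constant when $k\ge\log n$.
\end{coro}

Comparisons of a random vector with a Gaussian vector in an arbitrary norm, with a loss of $\sqrt{\log n}$, appear in the work of Eldan and Lehec \cite{EL} and are central to \cite{BK}.
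In Theorem \ref{thm_comparison} the invariance under $O(k)$ removes this loss.
By differentiating the equivariance relation we write a smoothed version of $F$ as $X\mapsto N(X)X$, where the matrix field $N$ has divergence-free rows.
This allows us to replace the two occurrences of $X$ by independent Gaussian matrices.
The field $N$ is made of a partial trace and a partial transpose of the Jacobian, both divided by $k-1$, and so it varies slowly in the Frobenius norm.
For Gaussian matrices, this kind of smallness removes the logarithm from the noncommutative Khintchine inequality, as was shown by Bandeira, Boedihardjo and van Handel \cite{BBH}.
The only loss that remains is a factor $\sqrt k$ in passing from $\Ell_k(K)$ back to $K$.
The position is found with Brouwer's theorem. A fixed point argument was used to select a different position by E.~Milman and Yifrach \cite{MY}.

Section \ref{sec_preliminaries} fixes the notation and states the known results that we use.
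Section \ref{sec_basic} contains the existence of balanced positions and the auxiliary estimates.
The results stated above are proved in Section \ref{sec_main}.

\section{Notation and preliminary results}
\label{sec_preliminaries}
General references are \cite{AGM, PisierBook, Schneider}.
The Euclidean norm of a vector is $|x|$. The operator and Frobenius norms of a matrix are $\|A\|_{op}$ and $\|A\|_F$, and $\langle A,B\rangle=\tr(A^\top B)$.
For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite.
The polar body of $K$ is $K^\circ$, so that $h_K=\|\cdot\|_{K^\circ}$.
The distance $d_K$ is the least $d$ for which some invertible matrix $Q$ satisfies
\begin{equation}
\label{eq_distance}
|Qx|\le\|x\|_K\le d\,|Qx|\qquad\text{for all }x .
\end{equation}
It does not depend on the position, and $d_{K^\circ}=d_K$.
The same notation applies to origin-symmetric bodies in the Euclidean space $\Mat$. Invariant bodies are origin-symmetric because $-\I\in O(k)$.

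The columns of $X\in\Mat$ are $x_1,\ldots,x_k$.
A linear operator $B$ on $\Mat$ is regarded as an $nk\times nk$ matrix with $n\times n$ blocks $B_{lj}$, so that the $l$-th column of $BX$ is $\sum_jB_{lj}x_j$.
If $\Phi:\Mat\to\Mat$ has columns $\Phi_1,\ldots,\Phi_k$, then its Jacobian $D\Phi$ has blocks $(D\Phi)_{lj}=\partial\Phi_l/\partial x_j$.
The derivative in the direction $Y$ is $\partial_Y$.

Let $g$ be a standard Gaussian vector in $\R^m$. For every matrix $Q$,
\begin{equation}
\label{eq_euclid}
\sqrt{2/\pi}\,\|Q\|_F\le\E|Qg|\le\|Q\|_F ,
\end{equation}
as one sees by reducing to diagonal $Q$ and using Jensen's inequality.
For $m=n$, polar coordinates give $\E\|g\|_K=M(K)\,\E|g|$, and hence
\begin{equation}
\label{eq_polar}
\sqrt{2n/\pi}\,M(K)\le\E\|g\|_K\le\sqrt n\,M(K).
\end{equation}
A square matrix of operator norm at most one is a convex combination of orthogonal matrices. Therefore every norm satisfies
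\begin{equation}
\label{eq_ideal}
\E\|Bg\|\le\|B\|_{op}\,\E\|g\| .
\end{equation}
We also use Gaussian integration by parts, $\E\,g_\alpha f(g)=\E\,\partial_\alpha f(g)$ for Lipschitz $f$, and the following inequality of Maurey and Pisier.

\begin{prop}[{\cite[Theorem 2.2]{Pisier86}}]
\label{prop_pisier}
Let $f$ be a $C^1$ map with bounded derivative from $\R^m$ to a finite-dimensional normed space, and let $g'$ be an independent copy of $g$. Then
\[
\E\|f(g)-\E f(g)\|\le\frac\pi2\,\E\|\partial_{g'}f(g)\| .
\]
\end{prop}

The next facts about nearest points are standard, see \cite{Moreau} and \cite[Sections 1.2 and 1.8]{Schneider}.
For a convex body $\CC$, the maps $X\mapsto\Pi_\CC(X)$ and $X\mapsto X-\Pi_\CC(X)$ are $1$-Lipschitz gradients of convex functions. In particular their Jacobians exist and are symmetric almost everywhere.
The point $\Pi_\CC(X)$ depends continuously on $\CC$, and $\|\Pi_\CC(X)\|_F\le\|X\|_F$ when $0\in\CC$.
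A point $T\in\CC$ equals $\Pi_\CC(X)$ if and only if $h_\CC(X-T)=\langle X-T,T\rangle$. Consequently,
\begin{equation}
\label{eq_residual}
h_\CC(X-\Pi_\CC(X))=\langle X-\Pi_\CC(X),\Pi_\CC(X)\rangle\le\tfrac14\|X\|_F^2 .
\end{equation}
If $\CC$ is invariant, then $\Pi_\CC$ is equivariant, because the nearest point is unique.

The last two results are needed only for Corollaries \ref{cor_qs} and \ref{cor_flat}.

\begin{prop}[\cite{PT}]
\label{prop_lowM}
For each integer $1\le m\le n$ there is a subspace $E\subseteq\R^n$ of codimension less than $m$ such that $K\cap E\subseteq Cm^{-1/2}\,\E h_K(g)\,\B^n$.
\end{prop}

\begin{prop}[\cite{Ban}, see also \cite{BLPS}]
\label{prop_flat}
If a translate of $K$ is disjoint from a full-rank lattice $\Lambda$, then the dual lattice contains $y\ne0$ with $h_K(y)\le CnM(K)M^*(K)$.
\end{prop}

\section{Basic Results}
\label{sec_basic}

We first construct the balanced positions and the contact measures. We then prove the three ingredients of Theorem \ref{thm_comparison}.

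\begin{prop}
\label{prop_existence}
Let $\CC\subseteq\Mat$ be an invariant convex body, and put $K=\{Te_1:T\in\CC\}$.
There is $A\in\symp$ such that $A\CC$ is balanced.
If $\CC$ is balanced, then $\B^n\subseteq K\subseteq2n\B^n$.
\end{prop}
\begin{proof}
By invariance, $T\theta\in K$ for all $T\in\CC$ and $\theta\in S^{k-1}$.
Also $Te_1e_1^\top\in\CC$, since it is the midpoint of $T$ and $T(2e_1e_1^\top-\I)$. Hence $x\theta^\top\in\CC$ for all $x\in K$ and $\theta\in S^{k-1}$.
It follows that, for $u\in\Sph$,
\begin{equation}
\label{eq_rows}
|T^\top u|\le h_K(u)\quad(T\in\CC),\qquad |R^\top u|\le\|u\|_K\,h_\CC(R)\quad(R\in\Mat).
\end{equation}

Put $S(\CC)=\frac14\E\,\Pi_\CC(\Gamma)\Gamma^\top$, so that $\CC$ is balanced if and only if $S(\CC)=\frac12\I$.
Integration by parts gives $S(\CC)=\frac1k\sum_j\E\,(D\Pi_\CC(\Gamma))_{jj}$, and thus $S(\CC)\in\sym$.
We have $\E|\Gamma^\top u|^2=4$ and $\E\|\Gamma\|_F^4=16k^{-2}nk(nk+2)\le48n^2$.
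With $T=\Pi_\CC(\Gamma)$, the bounds \eqref{eq_residual} and \eqref{eq_rows} and the Cauchy--Schwarz inequality give
\begin{align}
\langle S(\CC)u,u\rangle&=\tfrac14\E\langle T^\top u,\Gamma^\top u\rangle\le\tfrac12h_K(u),\label{eq_small}\\
1-\langle S(\CC)u,u\rangle&=\tfrac14\E\langle(\Gamma-T)^\top u,\Gamma^\top u\rangle\notag\\
&\le\tfrac1{16}\|u\|_K\,\E\big(\|\Gamma\|_F^2|\Gamma^\top u|\big)\le n\|u\|_K .\label{eq_large}
\end{align}
If $\CC$ is balanced, these say that $h_K(u)\ge1$ and $\|u\|_K\ge\frac1{2n}$. This proves the two inclusions.

For the existence, define $V:\sym\to\sym$ by $V(H)=S(e^H\CC)-\frac12\I$. This map is continuous by dominated convergence.
Replacing $\CC$ by $e^H\CC$ replaces $K$ by $e^HK$.
If $u$ is a unit eigenvector of $H$ with eigenvalue $t$, then $h_{e^HK}(u)=e^th_K(u)$ and $\|u\|_{e^HK}=e^{-t}\|u\|_K$.
Using \eqref{eq_small} when $t\le0$ and \eqref{eq_large} when $t\ge0$, we get
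\[
t\,\langle V(H)u,u\rangle\ge\tfrac12|t|-a|t|e^{-|t|}\ge\tfrac12|t|-a,
\]
where $a$ depends only on $K$.
Summing over an orthonormal basis of eigenvectors yields $\langle V(H),H\rangle\ge\frac12\|H\|_F-na$.
So $V$ points outwards on a large sphere in $\sym$. By Brouwer's theorem $V(H)=0$ for some $H$, and we take $A=e^H$.
\end{proof}

\begin{lemma}
\label{lem_contact}
For every $X\in\Mat$ there is a contact measure of $(K,X)$. Every such measure satisfies $\int h_K^2\,d\mu\le\frac14\|X\|_F^2$.
\end{lemma}
\begin{proof}
Let $\CC=\Ell_k(K)$, $T=\Pi_\CC(X)$ and $R=X-T$. If $R=0$, take $\mu=0$.
Otherwise, note that $\CC^\circ$ is the convex hull of the compact set of matrices $u\theta^\top/h_K(u)$ with $u\in\Sph$ and $\theta\in S^{k-1}$.
So we can write $R/h_\CC(R)=\sum_it_i\,u_i\theta_i^\top/h_K(u_i)$, with $t_i>0$ and $\sum_it_i=1$.
Pairing with $T$ and using \eqref{eq_residual}, we find $\langle T^\top u_i,\theta_i\rangle=h_K(u_i)$ for every $i$.
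Since $|T^\top u_i|\le h_K(u_i)$, this forces $T^\top u_i=h_K(u_i)\theta_i$.
Therefore $R=\sum_ic_iu_iu_i^\top T$ with $c_i>0$, and $\mu=\frac12\sum_ic_i(\delta_{u_i}+\delta_{-u_i})$ satisfies \eqref{eq_contact}.

For any contact measure, $\int h_K^2\,d\mu=\int|T^\top u|^2d\mu=\langle R,T\rangle\le\frac14\|X\|_F^2$.
\end{proof}

Let $k\geq2$. To an operator $B$ on $\Mat$ we associate an $n\times n$ matrix $W_1(B)$ and an operator $W_2(B)$ on $\Mat$, given by
\[
W_1(B)=\frac1{k-1}\sum_{j=1}^kB_{jj},\qquad W_2(B)_{lj}=\frac1{k-1}B_{jl}.
\]
Both are symmetric when $B$ is symmetric.
Each block of $B$ has operator norm at most $\|B\|_{op}$, and $\frac k{k-1}\le2$. Hence, for $i=1,2$,
\begin{equation}
\label{eq_W}
\|W_i(B)\|_{op}\le2\|B\|_{op},\qquad\|W_i(B)\|_F\le\frac{\sqrt k}{k-1}\|B\|_F\le\frac2{\sqrt k}\|B\|_F .
\end{equation}
In the second estimate it is important that $W_1(B)$ is measured as an $n\times n$ matrix.
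Define an operator $W(B)$ on $\Mat$ by
\[
W(B)X=W_1(B)X-W_2(B)X,
\]
where $W_1(B)$ acts by left multiplication. Then $W$ is linear and $W(\I)=\I$. (It is the Werner--Holevo map \cite{WH}, applied to the column index.)

\begin{prop}
\label{prop_kernel}
Let $\Phi:\Mat\to\Mat$ be an equivariant $C^2$ map, and put $N(X)=W(D\Phi(X))$.
Then $\Phi(X)=N(X)X$, and each of the $nk$ rows of $N$ is a divergence-free vector field on $\Mat$.
\end{prop}
\begin{proof}
Write $D=D\Phi(X)$. For $j\ne l$ let $\Omega=e_le_j^\top-e_je_l^\top$, so that $X\Omega=x_le_j^\top-x_je_l^\top$.
Differentiating $\Phi(Xe^{t\Omega})=\Phi(X)e^{t\Omega}$ at $t=0$ and taking the $j$-th column gives
\[
D_{jj}x_l-D_{jl}x_j=\Phi_l(X).
\]
The left-hand side vanishes for $j=l$. Summing over $j$ therefore gives
\[
\sum_{j=1}^kD_{jj}x_l-\sum_{j=1}^kD_{jl}x_j=(k-1)\Phi_l(X),
\]
which is the first assertion.

Let $\Phi_{aj}$ be the $(a,j)$ entry of $\Phi$, and let $\partial_{bj}$ be the derivative with respect to the $(b,j)$ entry of $X$.
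The entry of $(k-1)N$ in row $(a,l)$ and column $(b,j)$ is $\delta_{lj}\sum_i\partial_{bi}\Phi_{ai}-\partial_{bl}\Phi_{aj}$.
So the divergence of this row is
\[
\sum_{b,i}\partial_{bl}\partial_{bi}\Phi_{ai}-\sum_{b,j}\partial_{bj}\partial_{bl}\Phi_{aj}=0 .\qedhere
\]
\end{proof}

The parameters $s$ and $v$ in the next lemma are those of \cite{BBH}, where moment bounds of order $s+vp^{3/2}$ are obtained.
We need the order $s+v\sqrt p$, so we include a proof.
It uses the familiar splitting of a Gaussian variable into creation and annihilation operators, and we claim no priority for it.

\begin{lemma}
\label{lem_moments}
Let $A_1,\ldots,A_r$ be symmetric $m\times m$ matrices such that
\[
\sum_\alpha|A_\alpha u|^2\le s^2|u|^2\quad(u\in\R^m),\qquad\Big\|\sum_\alpha y_\alpha A_\alpha\Big\|_F\le v|y|\quad(y\in\R^r).
\]
Let $Y=\sum_\alpha g_\alpha A_\alpha$, where $g$ is a standard Gaussian vector in $\R^r$. Then, for every integer $p\ge1$,
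\[
\E\,Y^{2p}\preceq\big(2\sqrt{s^2+pv^2}\,\big)^{2p}\,\I .
\]
\end{lemma}
\begin{proof}
We first show that any vectors $\psi_1,\ldots,\psi_r\in\R^m$ satisfy
\begin{equation}
\label{eq_cross}
\sum_{\alpha,\beta}\langle A_\alpha\psi_\beta,A_\beta\psi_\alpha\rangle\le v^2\sum_\alpha|\psi_\alpha|^2 .
\end{equation}
For $1\le a\le m$ put $B_a=\sum_\alpha\langle\psi_\alpha,e_a\rangle A_\alpha$.
Expanding $\psi_\alpha$ and $\psi_\beta$ in coordinates, the left-hand side of \eqref{eq_cross} becomes
\[
\sum_{a,b}\langle B_be_a,B_ae_b\rangle\le\sum_{a,b}|B_ae_b|^2=\sum_a\|B_a\|_F^2\le v^2\sum_{a,\alpha}\langle\psi_\alpha,e_a\rangle^2 ,
\]
as claimed.

Consider the $\R^m$-valued polynomials $f$ in $g$, with the norm $\|f\|_2^2=\E|f|^2$.
The adjoint of $\partial_\alpha$ is $\partial_\alpha^*=g_\alpha-\partial_\alpha$, and $\partial_\beta\partial_\alpha^*=\partial_\alpha^*\partial_\beta+\delta_{\alpha\beta}$.
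Put $\mathcal Af=\sum_\alpha A_\alpha\partial_\alpha f$. Then $\mathcal A^*f=\sum_\alpha A_\alpha\partial_\alpha^*f$ and $Yf=\mathcal Af+\mathcal A^*f$.

Suppose that $f$ has degree at most $p$. Its Hermite expansion shows that $\sum_\alpha\|\partial_\alpha f\|_2^2\le p\|f\|_2^2$.
By the commutation relation and \eqref{eq_cross},
\[
\|\mathcal A^*f\|_2^2=\E\sum_\alpha|A_\alpha f|^2+\E\sum_{\alpha,\beta}\langle A_\alpha\partial_\beta f,A_\beta\partial_\alpha f\rangle\le(s^2+pv^2)\|f\|_2^2 .
\]
The polynomial $\mathcal Af$ also has degree at most $p$, so
\[
\|\mathcal Af\|_2^2=\E\langle f,\mathcal A^*\mathcal Af\rangle\le\sqrt{s^2+pv^2}\,\|f\|_2\|\mathcal Af\|_2 .
\]
Thus $\|Yf\|_2\le2\sqrt{s^2+pv^2}\,\|f\|_2$.
Apply this successively to $f=u,Yu,\ldots,Y^{p-1}u$ for a fixed $u\in\R^m$. Since $\|Y^pu\|_2^2=\langle(\E\,Y^{2p})u,u\rangle$, the lemma follows.
\end{proof}

\begin{lemma}
\label{lem_norm}
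Let $\CC$ be an origin-symmetric convex body in $\R^m$, and let $p\ge1$ be an integer with $2^p\ge d_\CC$.
Let $Y$ be a random symmetric $m\times m$ matrix with $\E\,Y^{2p}\preceq b^{2p}\,\I$, where $b>0$. If $g$ is a standard Gaussian vector independent of $Y$, then
\[
\E\|Yg\|_\CC\le5b\,\E\|g\|_\CC .
\]
\end{lemma}
\begin{proof}
Use the spectral decomposition to write $Y=Y_0+Y_1$, where $Y_0$ carries the eigenvalues of absolute value at most $2b$ and $Y_1$ carries the others.
By \eqref{eq_ideal}, $\E\|Y_0g\|_\CC\le2b\,\E\|g\|_\CC$.
Next, $Y_1^2\preceq(2b)^{2-2p}Y^{2p}$, and so $\E\,Y_1^2\preceq4^{1-p}b^2\,\I$.
Choose $Q$ as in \eqref{eq_distance} for the body $\CC$. Then
\[
\E\|Y_1g\|_\CC\le d_\CC\big(\E|QY_1g|^2\big)^{1/2}=d_\CC\big(\tr(Q\,\E[Y_1^2]\,Q^\top)\big)^{1/2}\le2b\|Q\|_F .
\]
By \eqref{eq_euclid}, $\|Q\|_F\le\sqrt{\pi/2}\,\E\|g\|_\CC$. Finally, $2+2\sqrt{\pi/2}<5$.
\end{proof}

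\section{Main Results}
\label{sec_main}

\begin{proof}[Proof of Theorem \ref{thm_comparison}]
Write $\|\cdot\|=\|\cdot\|_\CC$. Put
\[
p=1+\lfloor\log_2d_\CC\rfloor,\qquad\tau=\frac1{400\sqrt{1+p/k}},
\]
and define $\rho\in(0,1)$ by $\rho/\sqrt{1-\rho^2}=\tau$.
Below, $G,Z,G'$ are independent standard Gaussian matrices in $\Mat$, and the index $\alpha$ runs over the $nk$ coordinates of $\Mat$.

{\bf Smoothing.}
Almost everywhere, $DF$ is symmetric and $\|DF\|_{op}\le1$.
Integration by parts gives $\E\,(DF(G))_{lj}=\E\,F_l(G)g_j^\top$, where $g_j$ is the $j$-th column of $G$.
By equivariance under sign changes and permutations of the columns, these blocks vanish for $l\ne j$ and are all equal for $l=j$.
The diagonal blocks add up to $\E\,F(G)G^\top=\frac k2\I$. Hence $\E\,DF(G)=\frac12\I$.

Write $Z_X=\rho X+\sqrt{1-\rho^2}\,Z$ and define
\[
\Phi(X)=\rho^{-1}\,\E\,F(Z_X).
\]
The map $\Phi$ is smooth and equivariant, and $\E\|\Phi(G)\|\le\rho^{-1}\E\|F(G)\|$ by Jensen's inequality.
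We have $D\Phi(X)=\E\,DF(Z_X)$. Differentiating the Gaussian density gives
\begin{equation}
\label{eq_derivative}
\partial_\alpha D\Phi(X)=\tau\,\E\,[Z_\alpha\,DF(Z_X)] .
\end{equation}
Let $N=W(D\Phi)$. Then $N$ and its first derivatives are bounded, and $\E\,N(G)=W(\frac12\I)=\frac12\I$.

{\bf Decoupling.}
The matrices $G_1=(G+Z)/\sqrt2$ and $G_2=(G-Z)/\sqrt2$ are independent standard Gaussian matrices.
Let $\E_Z$ denote the expectation with $G$ fixed.
The rows of $N$ are divergence-free by Proposition \ref{prop_kernel}, so integration by parts gives $\E_Z\,N(G_1)Z=0$.
Since $G_2=G_1-\sqrt2Z$, it follows that
\[
\E_Z\,N(G_1)G_2=\E_Z\,N(G_1)G_1=\E_Z\,\Phi(G_1).
\]
Also $\E_ZG_2=G/\sqrt2$, and therefore
\[
\frac1{2\sqrt2}\,G=\E_Z\,\Phi(G_1)-\E_Z\big(N(G_1)-\tfrac12\I\big)G_2 .
\]
Take norms and expectations. Then, for each fixed value of $G_2$, apply Proposition \ref{prop_pisier} to the map $X\mapsto N(X)G_2$. We obtain
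\begin{equation}
\label{eq_decoupled}
\frac1{2\sqrt2}\,\E\|G\|\le\frac1\rho\,\E\|F(G)\|+\frac\pi2\,\E\big\|(\partial_{G'}N(G_1))\,G_2\big\| ,
\end{equation}
where $G_1,G_2,G'$ are independent.

{\bf The error term.}
Fix $X\in\Mat$ and $i\in\{1,2\}$, and consider the symmetric matrices $A_\alpha=W_i(\partial_\alpha D\Phi(X))$.
We check the hypotheses of Lemma \ref{lem_moments}.
The variables $Z_\alpha$ are orthonormal. So \eqref{eq_derivative}, Bessel's inequality and \eqref{eq_W} give, for every vector $u$,
\begin{align*}
\sum_\alpha|A_\alpha u|^2&=\tau^2\sum_\alpha\big|\E\,[Z_\alpha\,W_i(DF(Z_X))u]\big|^2\\
&\le\tau^2\,\E\big|W_i(DF(Z_X))u\big|^2\le4\tau^2|u|^2 .
\end{align*}
Now let $H\in\Mat$. By the symmetry of second derivatives, the column of $\partial_HD\Phi$ with index $\alpha$ is $\partial_H\partial_\alpha\Phi=(\partial_\alpha D\Phi)H$.
Using \eqref{eq_derivative} and Bessel's inequality again,
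\[
\|\partial_HD\Phi(X)\|_F^2=\tau^2\sum_\alpha\big\|\E\,[Z_\alpha\,DF(Z_X)H]\big\|_F^2\le\tau^2\|H\|_F^2 .
\]
Hence, by \eqref{eq_W},
\[
\Big\|\sum_\alpha H_\alpha A_\alpha\Big\|_F=\|W_i(\partial_HD\Phi(X))\|_F\le\frac{2\tau}{\sqrt k}\|H\|_F .
\]
So Lemma \ref{lem_moments} applies with $s=2\tau$ and $v=2\tau/\sqrt k$. It shows that $Y_i=W_i(\partial_{G'}D\Phi(X))$ satisfies
\[
\E\,Y_i^{2p}\preceq b^{2p}\,\I,\qquad\text{where}\quad b=4\tau\sqrt{1+p/k}=\frac1{100}.
\]
For $i=1$ this is an inequality between $n\times n$ matrices. It remains true when $Y_1$ is regarded as the operator of left multiplication on $\Mat$, because that operator is block diagonal with all diagonal blocks equal to $Y_1$.
Since $\partial_{G'}N(X)=Y_1-Y_2$ and $2^p\ge d_\CC$, Lemma \ref{lem_norm} yields
\[
\E\big\|(\partial_{G'}N(X))\,G_2\big\|\le10b\,\E\|G\|=\tfrac1{10}\E\|G\|
\]
for every $X$.

We insert this bound in \eqref{eq_decoupled}. As $\frac1{2\sqrt2}-\frac\pi{20}>\frac16$, we get $\E\|G\|\le6\rho^{-1}\E\|F(G)\|$.
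It remains to note that $\rho^{-1}\le2/\tau$ and $1+p/k\le2(1+k^{-1}\log d_\CC)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_invariant}]
By Proposition \ref{prop_existence} we may assume that $\CC$ is balanced. Put $\kappa=\sqrt{1+k^{-1}\log d_\CC}$ and
\[
F(X)=\frac{\sqrt k}2\,\Pi_\CC\Big(\frac2{\sqrt k}X\Big),\qquad R(X)=X-F(X).
\]
Both maps are equivariant $1$-Lipschitz gradients.
Since $\CC$ is balanced, $\E\,F(G)G^\top=\frac k2\I$. Since $\E\,GG^\top=k\,\I$, we also have $\E\,R(G)G^\top=\frac k2\I$.
Moreover, by \eqref{eq_residual},
\[
\|F(G)\|_\CC\le\frac{\sqrt k}2,\qquad\E\,h_\CC(R(G))\le\frac{\sqrt k}8\,\E\|\Gamma\|_F^2=\frac{n\sqrt k}2 .
\]
Apply Theorem \ref{thm_comparison} to $F$ with the body $\CC$, and to $R$ with the body $\CC^\circ$. This shows that every balanced body satisfies
\begin{equation}
\label{eq_two}
\E\|G\|_\CC\le C\kappa\sqrt k,\qquad\E\,h_\CC(G)\le C\kappa\,n\sqrt k .
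\end{equation}
By \eqref{eq_polar} in dimension $nk$, we conclude that $M(\CC)M^*(\CC)\le C\kappa^2$.
The last assertion follows from $d_\CC\le\sqrt{nk}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_balanced}]
Let $\CC=\Ell_k(K)$. Then $\{Te_1:T\in\CC\}=K$, so the existence of $A$ and the two inclusions follow from Proposition \ref{prop_existence}.

Assume now that $\CC$ is balanced. We have $\|T\|_\CC=\max_{\theta\in S^{k-1}}\|T\theta\|_K$.
If $Q$ is as in \eqref{eq_distance}, then
\[
k^{-1/2}\|QT\|_F\le\|QT\|_{op}\le\|T\|_\CC\le d_K\|QT\|_F .
\]
Thus $d_\CC\le\sqrt k\,d_K$, and the number $\kappa$ in \eqref{eq_two} satisfies $\kappa^2\le2(k+\log d_K)/k$.

Let $g_1,\ldots,g_k$ be the columns of $G$. Clearly $\|g_1\|_K\le\|G\|_\CC$.
For the dual estimate, choose $x_j\in K$ with $\langle x_j,g_j\rangle=h_K(g_j)$, and put $T=k^{-1/2}(x_1,\ldots,x_k)$.
Because $K$ is symmetric, $\|T\theta\|_K\le k^{-1/2}\sum_j|\theta_j|\le1$ for $\theta\in S^{k-1}$. So $T\in\CC$, and
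\[
h_\CC(G)\ge\langle T,G\rangle=\frac1{\sqrt k}\sum_{j=1}^kh_K(g_j).
\]
Taking expectations and using \eqref{eq_two}, we find
\[
\E\|g_1\|_K\le C\kappa\sqrt k,\qquad\E\,h_K(g_1)\le C\kappa\,n .
\]
By \eqref{eq_polar}, applied to $K$ and to $K^\circ$, these are the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $k=2+\lfloor\log d_K\rfloor$ and let $L$ be a $k$-balanced position of $K$. Since $d_L=d_K$, Theorem \ref{thm_balanced} gives
\[
M(L)M^*(L)\le C\,\frac{k+\log d_K}{\sqrt k}\le2C\sqrt k .
\]
As $1\le d_K\le\sqrt n$, this proves the upper bounds.

For completeness we recall why the cube $K=[-1,1]^n$ shows optimality.
By polar decomposition it suffices to consider the positions $AK$ with $A\in\symp$.
The average of $V^\top AV$ over all signed permutation matrices $V$ is $\frac{\tr A}n\I$.
These matrices preserve both $K$ and the Gaussian measure, so the triangle inequality gives
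\[
\E\,h_K(Ag)\ge\frac{\tr A}n\,\E\,h_K(g),\qquad\E\|A^{-1}g\|_K\ge\frac{\tr A^{-1}}n\,\E\|g\|_K .
\]
Since $\tr A\cdot\tr A^{-1}\ge n^2$, we get
\[
M(AK)M^*(AK)\ge\frac1n\,\E\max_i|\langle g,e_i\rangle|\cdot\E\sum_i|\langle g,e_i\rangle|\ge c\sqrt{\log(1+n)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_limit}]
By Theorem \ref{thm_balanced}, $\B^n\subseteq A_kK\subseteq2n\B^n$, so the matrices $A_k$ and $A_k^{-1}$ are bounded.
By the law of large numbers, $\Gamma_k\Gamma_k^\top\to4\,\I$ almost surely. We work on this event.
Since $h_{A_kK}\ge1$ on $\Sph$, Lemma \ref{lem_contact} shows that the measures $\mu_k$ have bounded mass.
Put $T_k=\Pi_{\Ell_k(A_kK)}(\Gamma_k)$ and $J_k=\int uu^\top d\mu_k$. By \eqref{eq_contact},
\[
T_k=(\I+J_k)^{-1}\Gamma_k .
\]

Fix a deterministic subsequence along which $A_k\to A\in\symp$, and put $L=AK$.
Let $\mu$ be the weak limit of $\mu_k$ along any further subsequence, and put $J=\int uu^\top d\mu$ and $P=2(\I+J)^{-1}$.
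Along this further subsequence $T_kT_k^\top\to P^2$. Hence $|T_k^\top u|\to|Pu|$ uniformly on $\Sph$, and also $h_{A_kK}\to h_L$ uniformly on $\Sph$.
The function $h_{A_kK}(u)-|T_k^\top u|$ is non-negative and has integral zero with respect to $\mu_k$.
In the limit, $|Pu|\le h_L(u)$ on $\Sph$, with equality on the support of $\mu$.
So $P\in\Ell_n(L)$. Moreover $2\,\I-P=JP$, and every $P'\in\Ell_n(L)$ satisfies
\[
\langle2\,\I-P,P'\rangle=\int\langle Pu,P'^\top u\rangle\,d\mu\le\int h_L^2\,d\mu=\langle2\,\I-P,P\rangle .
\]
Therefore $P$ is the point of $\Ell_n(L)$ nearest to $2\,\I$. In particular, $P$ is not random and does not depend on the further subsequence.

It follows that $T_k\Gamma_k^\top=(\I+J_k)^{-1}\Gamma_k\Gamma_k^\top\to2P$ almost surely along the fixed subsequence.
These matrices are bounded in $L^2$, because $\|T_k\Gamma_k^\top\|_F\le\|\Gamma_k\|_F^2$. So their expectations converge to $2P$ as well.
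The expectations all equal $2\,\I$, and we conclude that $P=\I$ and $J=\I$.
Thus $\B^n\subseteq L$, and $\mu$ is an isotropic measure supported in $\{u\in\Sph:h_L(u)=1\}=\Sph\cap\partial L$.
By Theorem \ref{thm_john}, $L$ is in John's position.
The unique ellipsoid of largest volume in $L$ is $A\B^n$, so $A=\I$.

Hence the whole sequence $A_k$ converges to $\I$. Applying the same argument to the whole sequence, with $L=K$, proves the assertion about the limit points of $\mu_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_qs}]
We follow Milman's iteration \cite{Milman}.
Let $K$ be the unit ball of the space, placed in the position given by Theorem \ref{thm_main}. Let $0<\eta\le1/2$ and $m=\lceil\eta n/2\rceil$.
Proposition \ref{prop_lowM} gives a subspace $E$ of codimension less than $m$ with $K\cap E\subseteq r\B^n$, where $r=Cm^{-1/2}\E\,h_K(g)$.
Let $P_E$ be the orthogonal projection onto $E$. We have $\dim E\ge m$, and $\E\|P_Eg\|_K\le\E\|g\|_K$ by \eqref{eq_ideal}.
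Apply Proposition \ref{prop_lowM} inside $E$ to the polar of $K\cap E$, and take polars again.
We obtain $E'\subseteq E$, with $\dim E'\ge n-2(m-1)\ge(1-\eta)n$, such that
\[
\tfrac1{r'}(\B^n\cap E')\subseteq P_{E'}(K\cap E)\subseteq r(\B^n\cap E'),\qquad r'=Cm^{-1/2}\E\|g\|_K .
\]
The middle set is the unit ball of a quotient of a subspace. By \eqref{eq_polar} and Theorem \ref{thm_main}, its distance to the ball is at most $rr'\le C\eta^{-1}\sqrt{\log(1+d_K)}$.

Let $f(\varepsilon)$ be the infimum of the distances to Euclidean space over all quotients of subspaces of dimension at least $(1-\varepsilon)n$.
Performing this operation twice again gives a quotient of a subspace. So the previous paragraph, with $\eta=\varepsilon/2$, yields
\[
f(\varepsilon)\le C\varepsilon^{-1}\sqrt{\log(1+f(\varepsilon/2))}.
\]
The number $a=\sup_{0<\varepsilon\le1/2}\varepsilon f(\varepsilon)/\sqrt{\log(1/\varepsilon)}$ is finite, since $f\le\sqrt n$.
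Substituting $f(\varepsilon/2)\le4a\varepsilon^{-2}$ in the last inequality gives $a\le C\sqrt{1+\log(1+4a)}$. Hence $a$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_flat}]
Let $AK$ be the position given by Theorem \ref{thm_main}. A translate of $AK$ is disjoint from the lattice $A\mathbb Z^n$, whose dual is $A^{-\top}\mathbb Z^n$.
Since $h_{AK}(A^{-\top}y)=h_K(y)$, the result follows from Proposition \ref{prop_flat}.
\end{proof}

\end{document}
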